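\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\tJ}{\mathbf{J}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\st}{\mathsf{t}}
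\newcommand{\sx}{\mathsf{x}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bs}{\bm{\sigma}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Stochastic diffusion along the $3:1$ mean motion resonance in the
restricted planar 3-body problem with small mass ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the restricted planar elliptic 3-body problem near the $3:1$ Kirkwood
gap, with mass ratio $\mu$ and eccentricity of Jupiter $e_0$. Guardia, Kaloshin,
Mart\'in and Roldan showed that, at times of order $e_0^{-2}$, the Jacobi constant
of suitable random orbits is distributed as an It\^o diffusion. They assume two
ans\"atze, checked numerically for one value of $\mu$. We prove such a limit
theorem with no ansatz, for every small $\mu$, on any interval of asteroid
eccentricities in $(0,0.57]$ that avoids a finite set independent of $\mu$. The
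convergence holds for whole paths. There are four steps.

1. \emph{(Averaged problem)} The resonant potential is a positive mixture of
Poisson kernels.

2. \emph{(Splitting)} Two complex collisions with Jupiter prevent the
separatrices of the circular problem from coinciding.

3. \emph{(Homoclinic channels)} On each level of the Jacobi constant in the
interval there is a transverse homoclinic orbit with nonzero Melnikov amplitude.

4. \emph{(Martingale analysis)} A Markov chain of unstable curves gives the
diffusion, also across homoclinic tangencies.
\end{abstract}

\tableofcontents

\section{Introduction}

The asteroid belt is almost empty where an asteroid would make three revolutions
for each revolution of Jupiter. Since Wisdom \cite{Wis}, this gap is attributed
to large changes of eccentricity caused by the resonance. When the eccentricity
$e_0$ of Jupiter is the smallest parameter, F\'ejoz, Guardia, Kaloshin and
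Rold\'an \cite{FGKR} obtained orbits with such changes by Arnold diffusion.
Guardia, Kaloshin, Mart\'in and Roldan \cite{GKMR,GKMR2} then showed that the
changes can follow a diffusion process.

These theorems are conditional. Their hypotheses were checked numerically for
$\mu\approx10^{-3}$, and the main one is that the separatrices of the resonance
split. As $\mu\to0$ the splitting is exponentially small, and \cite{FGKR} leaves
this limit open. Viswanath \cite{Vis} found homoclinic points near the resonances
for small $\mu$, and observed that no transverse ones had been constructed. We
prove the splitting at the $3:1$ resonance and obtain an unconditional diffusion
theorem.

\subsection{The restricted planar elliptic 3-body problem}

Let $q_0(t)$ be the Kepler motion with semimajor axis $1$, period $2\pi$,
eccentricity $e_0$ and perihelion on the positive horizontal axis at $t=0$. The
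restricted planar elliptic 3-body problem (RPE3BP) has Hamiltonian
\[
\mathcal H=\frac{|p|^2}{2}-\frac{1-\mu}{|q+\mu q_0(t)|}
-\frac{\mu}{|q-(1-\mu)q_0(t)|},\qquad q,p\in\RR^2 .
\]
The Jacobi constant $\tJ=\mathcal H-q\times p$ is conserved in the circular
problem (RPC3BP), that is, for $e_0=0$. Let $L^2$ and $\mathbf e$ be the
osculating semimajor axis and eccentricity of the asteroid. The resonance is
$L=L_0:=3^{-1/3}$. For $\mu=0$ the resonant orbits of eccentricity $e$ have Jacobi
constant
\[
\sJ(e)=-\frac1{2L_0^2}-L_0\sqrt{1-e^2}.
\]

\subsection{Diffusion along the resonance: main results}

\begin{definition}
Fix $\mu$. The RPE3BP \emph{diffuses} on a compact interval $\JJ$ if there are
smooth functions $\bb$ and $\bs>0$ on $\JJ$ with the following property. For
every interior point $J^*$ of $\JJ$ and every initial time $t_0$, there are
probability measures $\nu_{e_0}$ on the initial conditions, supported where
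$\tJ=J^*+O(e_0)$, such that the processes $s\mapsto\tJ(t_0+se_0^{-2})$ converge in
law in $C([0,\infty))$, as $e_0\to0$, to the solution of
\[
dJ_s=\bb(J_s)\,ds+\bs(J_s)\,dB_s,\qquad J_0=J^*.
\]
Here $B_s$ is a Brownian motion, and all processes are stopped on $\pa\JJ$.
\end{definition}

\begin{theorem}\label{thm:main}
There is a finite set $\mathcal Z\subset(0,0.57]$ with the following property.
For every interval $[e_-,e_+]\subset(0,0.57]\setminus\mathcal Z$ there are
$\mu_0,C>0$ such that, for every $\mu\in(0,\mu_0)$, the RPE3BP diffuses on
$[\sJ(e_-),\sJ(e_+)]$. For $e_0$ small, the orbits starting in the support of
$\nu_{e_0}$ satisfy, up to the stopping time,
\[
|L-L_0|\le C\sqrt\mu,\qquad |\mathbf e-\sJ^{-1}(\tJ)|\le C\sqrt\mu .
\]
\end{theorem}

Thus, up to $O(\sqrt\mu)$, the eccentricity follows the nondegenerate diffusion
$\sJ^{-1}(J_s)$ on an interval that does not depend on $\mu$. In particular there
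is Arnold diffusion of size independent of both $\mu$ and $e_0$. As $\mathcal Z$
is finite, the theorem covers all compact subintervals of some $(0,e_*)$.

The main ingredient concerns the circular problem and has no exceptional set.

\begin{theorem}\label{thm:split}
For every compact $\mathcal E\subset(0,0.57]$ there are $\mu_0,C>0$ such that the
following holds for $\mu\in(0,\mu_0)$ and $e\in\mathcal E$. On the level
$\tJ=\sJ(e)$, the RPC3BP has a hyperbolic periodic orbit with a transverse
homoclinic orbit, both contained in $|L-L_0|\le C\sqrt\mu$.
\end{theorem}

The probabilistic part holds for any $\mu$. It uses the Poincar\'e map $P_J$ of
the circular problem and the Melnikov amplitude $B$ of a homoclinic orbit, both
defined in Section~\ref{sec:coord}.

\begin{theorem}\label{thm:criterion}
Fix $\mu$ and a compact interval $\JJ$. Assume that:
\begin{itemize}
\item[\rm(H1)] $P_J$ has a hyperbolic fixed point $p_J$, analytic in $J\in\JJ$,
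whose period $T_J$ for the flow is not in $\pi\ZZ$;
\item[\rm(H2)] for each $J\in\JJ$, some transverse homoclinic orbit of $p_J$ has
$B\neq0$.
\end{itemize}
Then the RPE3BP diffuses on $\JJ$. The diffusing orbits can be kept, up to the
stopping time, in any given neighborhood of the union over $J\in\JJ$ of these
periodic and homoclinic orbits.
\end{theorem}

\begin{remark}[Comparison with \cite{GKMR}]
Theorem 1.1 of \cite{GKMR} gives convergence at each fixed time $s$, for
$\mu=0.95387536\times10^{-3}$, under its Ans\"atze 1 and 2. Ansatz 1 gives (H1)
and two transverse homoclinic channels. The third item of Ansatz 2 fails wherever
both channels have zero amplitude, so it gives (H2). Hence
Theorem~\ref{thm:criterion} strengthens that result for the mass of Jupiter as
well. It drops the other two items of Ansatz 2 and gives convergence of paths. It
also needs only one homoclinic orbit on each level, with no continuity in $J$, so
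$\JJ$ may contain tangencies.
\end{remark}

\begin{remark}[The measures]
As in \cite{GKMR}, $\nu_{e_0}$ is produced by a random choice of homoclinic
loops. The probabilities are smooth functions of the current Jacobi constant and
do not depend on $e_0$. Where a single channel is used, the choice is a fair coin
toss. This differs from Capi\'nski and Gidea \cite{CG}, who select orbits near a
Lagrange point so as to realize prescribed constant coefficients. Diffusion
limits for random cylinder maps and for Arnold's example appear in
\cite{CGK,KZZ}.
\end{remark}

\begin{remark}[What is not proved]
One would like Theorem~\ref{thm:main} for all $e\in(0,1)$ and for the mass of
Jupiter. We do not reach this. Our $\mu_0$ is not explicit, so for that mass (H1)
and (H2) still rest on numerics. The bound $0.57$ ensures that the resonant
ellipse never moves backwards in the rotating frame. The set $\mathcal Z$ is the
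zero set of an explicit analytic function (Lemma~\ref{lem:amp}), and we do not
prove that it is empty. Finally, as in \cite{GKMR}, the measures are singular.
\end{remark}

\subsection{Plan of the proof}

\begin{enumerate}
\item In Section~\ref{sec:avg} we represent the averaged potential by a positive
measure, and we compute the amplitude for small $\mu$.

\item In Section~\ref{sec:split} we show that the separatrices do not coincide.
The complex separatrix meets two singularities of the averaged potential. They
are pinches of complex collisions, of the kind studied by Poincar\'e
\cite[Ch.~VI]{Poi}. An orbit that passes within a few steps of one of them
changes its averaged energy by an amount of order one. A homoclinic orbit must
undo this change at the other one, and we show that this cannot always happen.
Excluding saddle connections by analytic continuation goes back to Ushiki
\cite{Ush}. Complex singularities also underlie the asymptotic splitting formulas
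obtained in other regimes, for instance in \cite{GS,GMS,BGG}. We need no
exponentially small estimate.

\item In Section~\ref{sec:trans} we pass from a crossing of finite order to a
transverse one, as in \cite{CR,BW,Ray}, keeping track of the amplitude.

\item In Section~\ref{sec:mart} we prove Theorem~\ref{thm:criterion}. We use
random unstable curves, in the spirit of Dolgopyat's standard pairs \cite{Dol},
twisted transfer operators as in \cite{FMT,GKMR}, and the method of perturbed
test functions \cite{EK}.
\end{enumerate}

\section{Coordinates and the Poincar\'e map}\label{sec:coord}

Identify $\RR^2$ with $\CC$ and put $Q=q+\mu q_0$, keeping the momentum $p$. Let
$(L,\ell,G,g)$ be the Delaunay variables of $(Q,p)$ in the frame that rotates with
unit angular velocity. We refer both angles to the \emph{aphelion}. With $a=L^2$
and $\beta=\sqrt{1-e^2}=G/L$, the position in this frame is $z=\zeta\ex^{\ii g}$,
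where
\[
\zeta=a(\cos u+e+\ii\beta\sin u),\qquad r=|\zeta|=a(1+e\cos u),\qquad
\ell=u+e\sin u .
\]
These elements differ from the barycentric ones by $O(\mu)$. The Hamiltonian
becomes
\begin{equation}\label{eq:H}
H=-\frac1{2L^2}-G-\mu R,\qquad
R=\frac1{|Q-q_0|}-\frac1{|Q|}-p\cdot\dot q_0 .
\end{equation}
Its value $J$ equals $\tJ$ for $e_0=0$, and $J=\tJ+O(e_0)$ in general.

Put $\eps=e_0\ex^{\ii t}$. By Kepler's equation, $q_0\ex^{-\ii t}$ and
$\dot q_0\ex^{-\ii t}$ are real analytic functions of $\eps\in\RR^2$, and
$q_0\ex^{-\ii t}=1+\frac12\eps-\frac32\bar\eps+O(|\eps|^2)$. Therefore $R$ depends
on $(e_0,t)$ only through $\eps$, and
\[
R=R_0+\Re(\eps R_1)+O(|\eps|^2),\qquad
\dot J=-\mu\Re(\ii\eps R_1)+O(|\eps|^2).
\]

We work near collisionless orbits along which $\dot g<0$. On the section
$\{g=0\}$ we use the coordinates $J$, $\eps$ and $\sx=(L,\ell)$. Denoting images
by a hat, the return map is
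\begin{equation}\label{eq:return}
\hat J=J+\Re(\eps\,\sa),\qquad \hat\eps=\ex^{\ii\st}\eps,\qquad \hat\sx=P .
\end{equation}
Here $\sa\in\CC$, the return time $\st$ and $P$ are real analytic functions of
$(J,\eps,\sx)$. For $\eps=0$ we get an area preserving map $P_J$.

Let $p_J$ be a hyperbolic fixed point of $P_J$ with $T=\st(p_J)\notin2\pi\ZZ$. At
$\eps=0$ define
\[
U(J)=\frac{\sa(p_J)}{\ex^{\ii T}-1},\qquad \sa^0=\sa-U\,(\ex^{\ii\st}-1),
\]
so that $\sa^0(p_J)=0$. The \emph{amplitude} of a homoclinic orbit $(\sx_n)$ is
\begin{equation}\label{eq:B}
B=\sum_{n\in\ZZ}\sa^0(\sx_n)\,\ex^{\ii t_n},\qquad t_0=0,\quad
t_{n+1}=t_n+\st(\sx_n).
\end{equation}
The series converges geometrically, and $|B|$ does not depend on the choice of
$\sx_0$. This is the usual Melnikov coefficient of the change of $J$ along the
loop, once the oscillation along the periodic orbit has been removed.

We will use Moser's normal form \cite{Mos}. Near $p_J$ there are analytic
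coordinates, depending analytically on $J$, in which
\begin{equation}\label{eq:moser}
P_J(x,y)=(\Lambda^{-1}x,\Lambda y),\qquad \Lambda=\Lambda(J,xy),\quad|\Lambda|>1 .
\end{equation}

\section{The averaged problem}\label{sec:avg}

From now on $a=3^{-2/3}$ and $e\in(0,0.57]$. Then
\begin{equation}\label{eq:range}
(1+e)^3<9(1-e),\qquad \beta>0.82 .
\end{equation}
The resonant angle is $\phi=-\ell-3g$, and we put $\kappa=\ex^{-\ii\phi}$. We write
$z^*$ for the analytic continuation of $\bar z$, and $\langle\cdot\rangle$ for the
average over $\ell\in[0,6\pi]$ at fixed $\phi$. Let
\[
W(\phi)=\big\langle[(1-z)(1-z^*)]^{-1/2}\big\rangle .
\]
Along a resonant Kepler orbit the frequencies of $p$ are multiples of $3$, while
those of $\dot q_0$ are $1$ and $2$ up to $O(e_0^2)$. So the last term of $R$
contributes neither to $\langle R_0\rangle$ nor to
$\langle R_1\ex^{-\ii g}\rangle$. In particular $\langle R_0\rangle=W-1/a$.

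\subsection{A positive representation of the potential}

Put $b=e/(1+\beta)$, $w=\ex^{\ii u}$, $Y=(w-b)/(w+b)$ and
\[
Z(w)=\zeta^3\ex^{-\ii\ell}
=\Big(\frac{a}{1+b^2}\Big)^3\frac{(w+b)^6}{w^4}\,\ex^{-e(w-1/w)/2}.
\]
Note that $Z\ge0$ for real $w$. Direct computation gives
\begin{gather}
z^3=\kappa Z(w),\qquad (z^*)^3=\kappa^{-1}Z(1/w),\qquad zz^*=r^2,\qquad
r=\frac{2a(1-\beta Y)}{1-Y^2},\label{eq:zZ}\\
d\log Z=\ii\Big(3Y-\frac ra\Big)du=\ii\omega\,d\ell,\qquad
\omega=\frac{3aY}{r}-1=\frac{\Pi(Y)}{2(1-\beta Y)},\label{eq:omega}
\end{gather}
where $\Pi(Y)=3Y(1-Y^2)-2(1-\beta Y)$. On the real orbit $|w|=1$ we have
$\Re\omega=3\beta a^2/r^2-1>0$, by \eqref{eq:range}.

Let $Y_a$ be the value of $Y$ at $w=1$. The cubic $\Pi$ is negative at $-1$, $0$
and $1$, and by \eqref{eq:range} it is positive at $Y_a$ and at $0.53$. So its
roots are real and satisfy
\[
Y_{**}<-1,\qquad 0<Y_*<Y_a<Y_\dagger<1,\qquad Y_*<0.53 .
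\]
Let $w_*\in(b,1)$ correspond to $Y_*$. On $(0,1]$ the function $Z$ decreases up to
$w_*$ and then increases, and the minimum is nondegenerate. Write
$Z_*=Z(w_*)=\ex^{-\psi_c}$. Then $\psi_c>0$, since $Z(1)=a^3(1+e)^3<1$. Also
\begin{equation}\label{eq:rbound}
r/a\le 3Y_*<1.59\qquad\text{for } w\in[w_*,1].
\end{equation}

\begin{proposition}\label{prop:poisson}
There is a nonzero finite positive measure $\mathfrak m$ on $(0,Z_*]$ such that
\[
W(\phi)=\int\frac{1-x^2}{1-2x\cos\phi+x^2}\,d\mathfrak m(x).
\]
\end{proposition}

\begin{proof}
We have $[(1-z)(1-z^*)]^{-1/2}=\sum c_mc_nz^m(z^*)^n$, where
\[
c_n=4^{-n}\binom{2n}{n}
=\frac1\pi\int_0^1\frac{\theta^{n}\,d\theta}{\sqrt{\theta(1-\theta)}}.
\]
Only terms with $m-n\in3\ZZ$ have nonzero average. Hence
$W=\sum_{j\in\ZZ}W_{|j|}\kappa^j$ with
\begin{equation}\label{eq:Wj}
W_j=\sum_{n\ge0}c_nc_{n+3j}\langle Z^jr^{2n}\rangle
=\frac1{2\pi^2}\int_0^1\frac{\theta^{3j}\,d\theta}{\sqrt{\theta(1-\theta)}}
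\oint_{|w|=1}\frac{Z^j\,d\ell}{\sqrt{1-\theta r^2}} .
\end{equation}
It suffices to show that the $W_j$ are the moments of a measure as in the
statement.

\emph{The contour.} Let $\mathcal C$ be the curve of steepest descent of $|Z|$
that leaves $Y_*$ into the upper half plane. Put $\al_+=\arg(1+Y)$ and
$\al_-=-\arg(1-Y)$. Integrating \eqref{eq:omega},
\[
\Im\log Z=2\al_--4\al_+
-\Big(\frac{1-\beta}{|1-Y|^2}+\frac{1+\beta}{|1+Y|^2}\Big)\Im Y .
\]
This vanishes on $\mathcal C$, so $\al_->2\al_+$ there. It follows that
$\Re Y>1/3$ on $\mathcal C$, because otherwise
$\al_-\le\arctan(\frac32\Im Y)\le2\arctan(\frac34\Im Y)\le2\al_+$.

The curve cannot return to $[1/3,Y_a]$, where $Z\ge Z_*$. Nor can it meet the
upper half of the real orbit or the half line $Y>1$, where $\Im\log Z>0$. There
are no critical points off the real axis. So $\mathcal C$ stays in
$\{|w|<1,\ \Im w>0\}$ and ends at $Y=\infty$, that is at $w=-b$, where $Z=0$.

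The inequality $r^2\ge1$ holds only for real $w$, and $0\le r<1$ on
$[w_*,1]\cup[-1,-b]$. We may therefore move the contour in \eqref{eq:Wj} to
$\mathcal C\cup\overline{\mathcal C}$. On $\mathcal C$ write
$Z=Z_*\ex^{-\sigma}$, so that $d\ell=\ii\,d\sigma/\omega$. The inner integral
becomes
\[
2\int_0^\infty (Z_*\ex^{-\sigma})^j\,
\frac{\Im\big(\omega\sqrt{1-\theta r^2}\big)}{|\omega|^2\,|1-\theta r^2|}\,d\sigma .
\]
If the density is positive, then $\mathfrak m$ is obtained by pushing forward
under $(\theta,\sigma)\mapsto\theta^3Z_*\ex^{-\sigma}$. So we must show that
$\Theta=\arg\omega+\frac12\arg(1-\theta r^2)$ lies in $(0,\pi)$ on $\mathcal C$.

\emph{Lower bound.} On $\mathcal C$ we have $\Im r<0$, and \eqref{eq:zZ} gives
$\arg r\ge-\al_+>-\pi/2$. As $\arg Y\in(0,\pi/2)$, we get $\Im\omega>0$ and
$\Im(1-\theta r^2)>0$. Thus $\Theta>0$.

\emph{Upper bound.} For real $y$ let $\angle(y)=\arg(Y-y)\in(0,\pi)$, which
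increases with $y$. By \eqref{eq:omega},
\[
\arg\omega=\angle(Y_*)+\angle(Y_{**})+\angle(Y_\dagger)-\angle(1/\beta)
<\angle(Y_*)+\angle(-1).
\]
Since $2a<1$, we can write $1-\sqrt\theta\,r=(Y-y_1)(Y-y_2)/(Y^2-1)$ with
$-1<y_1<0<y_2<1$. Also $\arg(1+\sqrt\theta\,r)<0$. Hence
$\arg(1-\theta r^2)<\angle(0)-\angle(-1)$. Altogether
$\Theta<\angle(Y_*)+\angle(0)$, and this is less than $\pi$ because
$\Re Y>1/3>Y_*/2$.
\end{proof}

In particular $W$ is an increasing function of $\cos\phi$. It has a unique
maximum, at $\phi=0$, and $\lambda^2:=-W''(0)>0$. We put
$v_0(\phi)=\sqrt{2(W(0)-W(\phi))}$.

\subsection{The periodic orbit and the symmetric homoclinic orbit}\label{sec:real}

On the level $J=\sJ(e)$ of the circular problem let
\[
h=\frac{2\pi\sqrt{3\mu}}{L_0^2},\qquad v=\frac{2\pi}{h}\,(3-L^{-3}).
\]
Integrating the equations of \eqref{eq:H} to first order in $\mu$ gives
\begin{equation}\label{eq:euler}
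P_J(\phi,v)=(\phi,v)+h\,(v,-W'(\phi))+O(h^2)
\end{equation}
for bounded complex $v$ and $\phi$ in a complex neighborhood of $\RR$. The
\emph{averaged system} $\dot\phi=v$, $\dot v=-W'(\phi)$ has the energy
$E=\frac12v^2+W(\phi)-W(0)$. Let $\phi_0(s)$ be its separatrix on $v=v_0(\phi)$,
with $\phi_0(0)=\pi$.

We use the following standard facts on analytic maps of the form
\eqref{eq:euler}; see \cite{FS,Vis}. They follow from the implicit function
theorem and the graph transform. For small $h$ there is a hyperbolic fixed point
$p_J=O(h)$, analytic in $J$, with positive eigenvalues. Its local invariant
manifolds are holomorphic graphs over a complex disc independent of $h$, and they
are $O(h)$-close to those of the averaged system. Their orbits approach $p_J$ at a
rate $\ex^{-ch|n|}$. The upper unstable branch continues as a real analytic graph
$v=v^u(\phi)=v_0(\phi)+O(h)$ up to $\phi=3\pi/2$.

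The circular problem is reversible under $(\ell,g)\mapsto(-\ell,-g)$. So the upper
stable branch is $v=v^u(2\pi-\phi)$, and the two branches meet at $\phi=\pi$. We
call the orbit of this point the \emph{symmetric homoclinic orbit}.

Define $\Omega=\pa_eW$, $S=\langle R_1\ex^{-\ii g}\rangle$ and
\[
M(e)=\int_0^{2\pi}\frac{\Omega(0)S(\phi)-S(0)\Omega(\phi)}{v_0(\phi)}\,d\phi,
\qquad
\mathcal Z=\{e\in(0,0.57]:\ \Omega(0)M(e)=0\}.
\]

\begin{lemma}\label{lem:amp}
The set $\mathcal Z$ is finite. Let $e$ range over a compact subset of
$(0,0.57]\setminus\mathcal Z$. Then, for small $\mu$, we have $0<|T-2\pi|<\pi$, and
the symmetric homoclinic orbit has $B\ne0$.
\end{lemma}

\begin{proof}
We have $\dot g=-1-\mu\pa_GR_0$ and $\pa_G=-\frac{\beta}{Le}\pa_e$. So at $\eps=0$,
in the $C^1$ norm,
\[
\st=2\pi+\frac{2\pi\mu\beta}{L_0e}\,\big(\Omega(\phi)+O(h)\big),\qquad
\sa=-2\pi\ii\mu\,\big(S(\phi)+O(h)\big).
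\]
This gives the claim on $T$. It also gives
$\sa^0=-2\pi\ii\mu\,[S-S(0)\Omega/\Omega(0)+O(h)]$ in $C^1$. Since $\sa^0(p_J)=0$,
the terms of \eqref{eq:B} are $O(\mu\ex^{-ch|n|})$. Moreover $t_n=2\pi n+O(\mu n)$,
and $\sx_n$ follows the separatrix at time $nh$. By dominated convergence,
$hB/\mu\to-2\pi\ii M/\Omega(0)$, uniformly in $e$. So $B\ne0$.

The functions $\Omega(0)$ and $M$ are analytic on a neighborhood of $(0,0.57]$. It
remains to show that they do not vanish for small $e>0$. We have
\[
\langle r^{2n}\rangle=a^{2n}\big(1+\tfrac12n(2n+1)e^2\big)+O(e^4),\qquad
\langle Zr^{2n}\rangle=\tfrac14a^{2n+3}\gamma_n\,e^2+O(e^4),
\]
where $\gamma_n=(2n+7)(n+4)+\frac12$ is the coefficient of $x^2$ in
$(1+x)^{2n+7}\ex^x$. By \eqref{eq:Wj},
$W=W|_{e=0}+e^2(s_1+f_1\cos\phi)+O(e^4)$ with
\[
s_1=\tfrac12\sum_n c_n^2\,n(2n+1)a^{2n},\qquad
f_1=\tfrac12\sum_n c_nc_{n+3}\,\gamma_n\,a^{2n+3}.
\]
In particular $\Omega(0)>0$ for small $e$.

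The expansion of $q_0\ex^{-\ii t}$ shows that $|Q-q_0|^{-1}$ contributes
$\sum c_mc_n(3n-m+1)z^m\bar z^n$ to $R_1$. Only the terms with $m-n-1=3j$
contribute to $S$, and they are $O(e^{|2j+1|})$. For $j=0$ and $j=-1$ we use
\[
\zeta^m\bar\zeta^n=a^{m+n}\ex^{\ii(m-n)\ell}
\Big(1+\tfrac e2(3m-n)\ex^{-\ii\ell}+\tfrac e2(3n-m)\ex^{\ii\ell}+O(e^2)\Big).
\]
This gives $S=e(s_2+f_2\ex^{\ii\phi})+O(e^3)$ with
\[
s_2=\sum_n c_nc_{n+1}\,n(2n+3)a^{2n+1},\qquad
f_2=\sum_n c_nc_{n+2}\,(2n+7)(n+3)a^{2n+2}.
\]
Therefore $M=8e\,(f_1s_2-s_1f_2)/\sqrt{f_1}+O(e^3)$. Comparing the series term by
term, $s_2\le\frac52a\,s_1$ and $f_1\le af_2$. As $\frac52a^2<1$, we get $M<0$ for
small $e$.
\end{proof}

\section{The splitting of the separatrices}\label{sec:split}

\begin{proposition}\label{prop:noncoinc}
For $e$ in a compact subset of $(0,0.57]$ and $\mu$ small, the upper stable and
unstable branches of $p_J$ do not coincide.
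\end{proposition}

We fix $e$. All the constants below can be chosen uniformly for nearby values of
$e$, so the statement for compact sets follows.

\subsection{Analytic continuation of the return map}

A fixed real section can be hit by complex collisions, so we use a slightly
tilted one. Regard $\phi$ as a number rather than an angle, and fix a small
$\epsilon>0$. Let $f$ be the return map, in the coordinates $(\phi,v)$, to
\[
\{\ell=-\pi+\epsilon(\phi-\pi)\pmod{6\pi}\}.
\]
It has the form \eqref{eq:euler} and is reversible under
$(\phi,v)\mapsto(2\pi-\phi,v)$. It has saddles near $\phi=0$ and $\phi=2\pi$, both on
the periodic orbit of $p_J$. We must show that the unstable manifold of the first
is not the stable manifold of the second.

Let $u_0(\phi)$ be the value of $u$ on the section, near $-\pi$. A path from $u_0$
to $u_0+6\pi$ is \emph{admissible} for $\phi$ if $(1-z)(1-z^*)r\neq0$ along it, for
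the resonant Kepler orbit with this $\phi$. Suppose that admissible paths are
chosen continuously in $\phi$, starting from the real ones. We can then integrate
the equations along them, with $\ell$ as the independent variable. This continues
$W$ and $f$ holomorphically, and \eqref{eq:euler} persists on compact sets.

\begin{lemma}\label{lem:paths}
Fix $\psi_1>\psi_c$. For $\epsilon$ small, $f$ continues in this way to $\phi$ in a
neighborhood of
\[
\mathcal U=\{0<\Re\phi<2\pi,\ |\Im\phi|<\psi_1\}\cup
\big(\{0,2\pi\}+\ii[0,\psi_c)\big).
\]
\end{lemma}

\begin{proof}
\emph{The open strip.} Here $\kappa\notin[0,\infty)$. Consider the points $u$,
modulo $6\pi$, where $z=1$ or $z^*=1$. Such a point can be multiple, meet a point
of the other kind, or meet a zero of $r$, only if $Z'(w)=0$, $Z'(1/w)=0$, $r^2=1$ or
$r=0$. All these equations force $w$ to be real. Then $Z\ge0$, and \eqref{eq:zZ}
would give $\kappa>0$. So none of this happens.

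These points do not meet $u_0$ either. Indeed, $z=1$ at $u_0$ means
$\phi=2\pi k-\ii\log Z$ for some $k\in\ZZ$. Let $\omega_p>0$ be the value of $\omega$
at the perihelion. By \eqref{eq:omega},
\[
\Re\phi=2\pi k+(2k-1)\pi\omega_p\epsilon+O(\epsilon^2),
\]
which is outside $[0,2\pi]$. The case $z^*=1$ is the complex conjugate one.

By \eqref{eq:omega}, the points move with velocities $du/d\phi$ that are bounded
for $\phi$ in compact sets. Extend these velocities, that of $u_0$, and the
velocity zero at the zeros of $r$, to a bounded $6\pi$-periodic vector field. Its
flow along the segments issuing from $\phi=\pi$ carries the real path to
admissible paths.

\emph{The edges.} By symmetry, take $\phi=\ii\psi$ with $0\le\psi\le\psi_c$, so that
$\kappa\in[1,Z_*^{-1}]$. We go vertically from $u_0$ to the line $|w|=\varrho$, where
$\varrho\in[w_*,1]$, follow it for a length $6\pi$, and come back vertically.

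On the vertical parts, $\Re u$ differs from $-\pi$ (mod $6\pi$) by a nonzero amount
of order $\epsilon$. For $w\in(-1/b,-b)$ we have $Y>1$ and $r<a$, so $3Y-r/a>2$. By
\eqref{eq:omega}, $Z(w)$ and $Z(1/w)$ have small nonzero arguments on these parts.
Hence they are admissible.

On $|w|=\varrho$, the formula for $Z$ shows that $|Z(w)|\le Z(\varrho)$, with
equality only at $w=\varrho$. It also shows that
$|Z(1/w)|\le Z(1/\varrho)\ex^{e(1/\varrho-\varrho)}$. Since
$e(1/\varrho-\varrho)\le2(r(\varrho)/a-1)$ and $a^6=1/81$, \eqref{eq:rbound} gives
\begin{equation}\label{eq:circle}
Z(\varrho)\max_{|w|=\varrho}|Z(1/w)|\le\frac{1.59^6}{81}\,\ex^{1.18}<1 .
\end{equation}
So for $\psi<\psi_c$ we can choose $\varrho$ with $|z|<1$ and $|z^*|<1$ on the whole
line. Take $\varrho=1$ if $\kappa Z(1)<1$, and otherwise take $\kappa Z(\varrho)$
slightly below $1$. By the maximum principle the suitable $\varrho$ form an
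interval, so the choices are homotopic.

The two continuations agree near real $\phi$, hence on their connected overlaps.
\end{proof}

At $\phi=\ii\psi_c$ the path is pinched. Put $\de=\ii(\phi-\ii\psi_c)$ and
\[
\mathcal V=\{0<|\de|<\de_0,\ -\pi/4<\arg\de<5\pi/4\}.
\]
The edge below $\ii\psi_c$ is $\de>0$, and the strip is $\Im\de>0$. We denote by
$\Delta$ the increment under $f$.

\begin{lemma}\label{lem:pinch}
There are $A>0$, $\varsigma\in\CC$ and $\de_0,C>0$ such that $f$ continues to
$\de\in\mathcal V$, $h(1+|v|)\le|\de|/C$, where
\[
\Delta\phi=hv+O\big(h^2/|\de|+h^2|v|^2\big),\qquad
\Delta v=-h\,\mathsf k(\phi,hv)+O\big(h^3/|\de|^3\big).
\]
The function $\mathsf k(\phi,\Gamma)$ is holomorphic for $|\Gamma|\le|\de|/C$, and
\[
\mathsf k(\phi,\Gamma)=\frac{-\ii A}{\de+\varsigma\Gamma}+O(|\de|^{-1/2}),\qquad
\mathsf k(\phi,0)=W'(\phi).
\]
In particular, with a real constant,
\begin{equation}\label{eq:log}
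W=-A\log\de+\mathrm{const}+O(|\de|^{1/2}).
\end{equation}
The analogous statement holds at $2\pi+\ii\psi_c$, in the reflected sector.
\end{lemma}

\begin{proof}
Take the previous path for $\psi=\psi_c$ and $\varrho=w_*$. By \eqref{eq:circle},
$|z^*|<1$ on its horizontal part. There $z=1$ at exactly one point,
$u_*=-\ii\log w_*$, and $1-z=c(u-u_*)^2+\cdots$ with $c>0$.

Consider the Kepler orbit on the level $J$ with initial data $\phi$ and
$\Gamma=hv$. The holomorphic Morse lemma gives a coordinate $\xi$ near $u_*$ in which
\[
1-z=D+\xi^2,\qquad
D=\tfrac13(\de+\varsigma\Gamma)+O(|\de|^2+|\Gamma|^2).
\]
The coefficient of $\de$ comes from the fact that the critical value of $z$ is
$\ex^{-\de/3}$ when $\Gamma=0$. Inside a small fixed disc $|\xi|\le\xi_0$, replace
the path by the diameter of direction $\frac12\arg\de$, joined to the old path by
arcs of $|\xi|=\xi_0$. On the new part, $|1-z|\ge c(|\de|+|\xi|^2)$. This remains true
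if $(L,G,\phi)$ is displaced by at most $|\de|/C$ at fixed $\ell$.

In this tube the first and second derivatives of $R_0$ are
$O((|\de|+|\xi|^2)^{-3/2})$ and $O((|\de|+|\xi|^2)^{-5/2})$. Their absolute integrals
along the path are $O(|\de|^{-1})$ and $O(|\de|^{-2})$. So the true solution stays
within $O(\mu/|\de|)$ of the Kepler one, which keeps it inside the tube. This gives
the formula for $\Delta\phi$. It also shows that $\Delta L$ equals the integral of
$\mu\,\pa_\ell R_0\,dt$ along the Kepler orbit, up to $O(\mu^2/|\de|^3)$. That
integral defines $\mathsf k$, and $\mathsf k(\phi,0)=W'(\phi)$ as in
\eqref{eq:euler}.

Up to $O(\log|\de|)$, the function $\mathsf k$ has the form
\[
\int\frac{\chi(\xi,\phi,\Gamma)\,d\xi}{(D+\xi^2)^{3/2}}
=\frac{2\chi(0,\phi,\Gamma)}{D}+O(|\de|^{-1/2})
\]
with $\chi$ holomorphic. So $\mathsf k=c'/(\de+\varsigma\Gamma)+O(|\de|^{-1/2})$ for
a constant $c'$. Finally, for $\de>0$,
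\[
W=\int\frac{\chi_0(\xi)\,d\xi}{\sqrt{D+\xi^2}}+O(1)=-\chi_0(0)\log\de+O(1),
\]
where $\chi_0(0)$ is the value of $\frac1{6\pi}\frac{d\ell}{d\xi}(1-r^2)^{-1/2}$ at
the pinch. This value is positive. Hence $c'=-\ii A$ with $A=\chi_0(0)$.
\end{proof}

\subsection{The complex separatrix of the averaged system}

Consider a solution of the averaged system with $|E|<1$, near $\ii\psi_c$. By
\eqref{eq:log}, $v^2=2A\log\de+O(1)$. We take the branch with $v$ close to
$\ii|v|$. The time elapsed from the singularity, $t^-=\int_{\ii\psi_c}^\phi d\phi/v$,
satisfies
\begin{equation}\label{eq:time}
t^-=\frac{\de}{\ii v}\big(1+O(|v|^{-2})\big),\qquad
\pa_Et^-=O(|\de||v|^{-3}).
\end{equation}
Thus $\arg(-t^-)=\arg\de+o(1)$ and $d\log t^-/d\log\de=1+o(1)$. So $(t^-,E)$ are
coordinates over $\mathcal V$ if $\de_0$ is small.

\begin{lemma}\label{lem:sep}
There are $\rho,\tau_c>0$ such that $\phi_0$ extends to a bounded continuous function
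on $0\le\Im s\le\rho$, holomorphic except at $\mp\tau_c+\ii\rho$. It sends these two
points to $\ii\psi_c$ and $2\pi+\ii\psi_c$, and all other points into $\mathcal U$
(for $\psi_1$ large). Let $\mathcal A$ be the image of the segment between the two
points. Then the time of flight
\[
F(E)=\int_{\mathcal A}\frac{d\phi}{\sqrt{2(E+W(0)-W(\phi))}}
\]
is holomorphic and nonconstant near $E=0$, and $F(0)=2\tau_c$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:poisson}, $\Im W\ne0$ if $\cos\phi\notin\RR$, and $W<W(0)$
if $\cos\phi<1$. So in the strip $0<\Re\phi<2\pi$ the function $v_0$ is holomorphic
with positive real part. Let $s(\phi)=\int_\pi^\phi d\phi/v_0$. The strip is convex
and $\Re s'>0$, so $s$ is injective. Along vertical lines $\Im s$ increases. It
tends to $\infty$, locally uniformly in $\Re\phi$, because $W\to0$.

On the edge $\phi=\ii\psi$, $0<\psi<\psi_c$, we have $v_0\in\ii\RR_+$. Near $0$ we have
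$s=\lambda^{-1}\log\phi+\mathrm{const}+o(1)$ with a real constant. Hence
$\Im s=\rho:=\pi/(2\lambda)$ on this edge, and $\Im s<\rho$ just to its right. By
\eqref{eq:log}, $s$ is continuous at $\ii\psi_c$. On the edge just above this point,
$\Im W$ is close to $-\pi A$, so that $\Re(1/v_0)>0$ and $\Im s>\rho$. The other edge
is symmetric.

Therefore the level set $\Im s=\rho$ in the open strip is a bounded graph
$\mathcal A$ over $(0,2\pi)$, joining $\ii\psi_c$ to $2\pi+\ii\psi_c$. The map $s$ sends
the region between $(0,2\pi)$ and $\mathcal A$ conformally onto $0<\Im s<\rho$, and
$\phi_0$ is its inverse. The real part of $s$ increases along horizontal lines and
vanishes on $\Re\phi=\pi$, so $\tau_c=-\Re s(\ii\psi_c)>0$.

The arc $\mathcal A$ has finite length. On it, $W-W(0)$ stays at a positive distance
from $[0,\infty)$. Near the endpoints this holds because $|\Im W|\to\pi A$, by
\eqref{eq:log} and \eqref{eq:time}. So $F$ is holomorphic near $[0,\infty)$, and
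$F(E)\to0$ as $E\to+\infty$. Since $F(0)=2\tau_c\ne0$, it is not constant.
\end{proof}

\subsection{Passage near the singularities}

Let $\tau$ be the time of the averaged system, counted from $\phi=\pi$. We use
$(\tau,E)$ as coordinates near the complex separatrix. The two singularities are
reached at times $\tau_\pm(E)$, holomorphic for small $E$, with
\[
\tau_\pm(0)=\pm\tau_c+\ii\rho,\qquad \tau_+-\tau_-=F .
\]
Put $t^\pm=\tau-\tau_\pm(E)$, in agreement with \eqref{eq:time}. We remove a wedge
above each singularity and define
\[
\DD=\Big\{|\Re\tau|<\tau_*+\tau_c,\ \ -\epsilon_1<\Im\tau<\rho+\epsilon_1,\ \
|E|<\epsilon_2,\ \ \Im t^\pm<-Kh+\tfrac13|\Re t^\pm|\Big\}.
\]
We choose, in this order, $\tau_*$ large, $\epsilon_1$ small, $\epsilon_2$ small, $K$
large and $h$ small. By Lemmas~\ref{lem:paths}--\ref{lem:sep} and \eqref{eq:time},
$f$ is holomorphic near $\overline\DD$. Over $|\Re\tau\pm\tau_*|\le\tau_c$, the local
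unstable and stable manifolds are graphs $E=E^u(\tau)=O(h)$ and
$E=E^s(\tau)=O(h)$, respectively. The reversor composed with complex conjugation
acts as $(\tau,E)\mapsto(-\bar\tau,\bar E)$ and preserves $\DD$. Constants do not
depend on $K$ unless this is indicated.

\begin{lemma}\label{lem:step}
Let $t=t^-$ where $\Re\tau\le\frac34\tau_c$, or $t=t^+$ where
$\Re\tau\ge-\frac34\tau_c$. On $\overline\DD$,
\[
\Delta E=O(h^2/|t|^2),\qquad \Delta t=h+O(h^2/|t|).
\]
If $h\to0$ and $t^-/h\to\sigma\in\CC$, then $\Delta t^-/h\to1$ and
\begin{equation}\label{eq:jump}
\Delta E\to A\Big(\frac1{\sigma-\ii\varsigma}-\log\Big(1+\frac1\sigma\Big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Away from the singularities this is \eqref{eq:euler}. We treat the left
singularity; the estimates at the right one are the same. Let
$\eta=h|v|/|\de|$, which is comparable to $h/|t|=O(1/K)$. Cauchy's estimate gives
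$\mathsf k(\phi,hv)=W'+O(\eta/|\de|)$. Since $|\de||v|^2$ is bounded,
Lemma~\ref{lem:pinch} gives
\[
\Delta\phi=hv\big(1+O(\eta|v|^{-2})\big),\qquad \Delta v=-hW'+O(\eta^2/|v|).
\]
Now $W'=O(|\de|^{-1})$ and $W''=O(|\de|^{-2})$. So the terms $\pm hvW'$ cancel in
\[
\Delta E=v\,\Delta v+\tfrac12(\Delta v)^2+\Delta W ,
\]
and what remains is $O(\eta^2)$. By \eqref{eq:time}, it follows that
$\Delta t=h(1+O(\eta|v|^{-2}))$.

If $t/h\to\sigma$, then $|v|\to\infty$ and $\de/(\ii hv)\to\sigma$. Hence
$\Delta t/h\to1$ and $\Delta v\to0$. Lemma~\ref{lem:pinch} gives
$v\,\Delta v\to A/(\sigma-\ii\varsigma)$, and \eqref{eq:log} gives
$\Delta W\to-A\log(1+1/\sigma)$.
\end{proof}

Let $n=\lfloor\tau_*/h\rfloor$ and
\[
\mathcal R=\{|\Re s|\le\tau_c/2,\ 0\le\Im s\le\rho+\epsilon_1\}.
\]
For $s\in\mathcal R$, let $x_0(s)$ be the point of the local unstable manifold with
$\tau=s-\tau_*$. Let $x_j=f^j(x_0)$ have coordinates $(\tau_j,E_j)$.

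\begin{lemma}\label{lem:passage}
Suppose that $x_0,\dots,x_{2n}\in\overline\DD$.
\begin{itemize}
\item[\rm(a)] We have $|E_j|\le C/K$, $\ \tau_j=\tau_0+jh+O(1/K)$ and
$\Im\tau_j\le\rho+C/K$.
\end{itemize}
Suppose also that $x_{2n}$ lies on the local stable manifold. Then:
\begin{itemize}
\item[\rm(b)] $|\Im F(E_n)|\le C\sqrt h$.
\item[\rm(c)] If some $x_j$ lies on $\pa\DD$, then $|E_n|\ge c_K$, where $c_K>0$ does
not depend on $h$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d_-$ be the minimum of $|t^-_j|$ for $j\le n$, attained at $j_0$. Let $d_+$ be
the minimum of $|t^+_j|$ for $j\ge n$. Both are at least $Kh/2$. By
Lemma~\ref{lem:step}, $|\Delta t^--h|\le h/10$ as long as
$\Re\tau\le\frac34\tau_c$. Hence
\begin{equation}\label{eq:dist}
|t^-_j|\ge c\,(d_-+|j-j_0|h).
\end{equation}
Summing the estimates of Lemma~\ref{lem:step}, we get for $j\le n$
\[
E_j=O(h/d_-),\qquad t_j^-=t_0^-+jh+O(h|\log h|).
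\]
By induction on $j$, this also shows that the first half of the orbit stays in
$\Re\tau\le\frac34\tau_c$. In the same way, along the second half $E$ varies by
$O(h/d_+)$, and $t^+$ advances by $h$ per step with total error $O(h|\log h|)$.

When $\Re t^\pm$ changes sign, the orbit is below the wedge, so $\Im t^\pm\le0$. On the
corresponding half of the orbit we therefore have
\begin{equation}\label{eq:depth}
-d_\pm-O(h|\log h|)\le\Im t_j^\pm\le O(h|\log h|).
\end{equation}
This proves (a).

For (b), let $d=\max(d_-,d_+)$. Both ends of the orbit have $E=O(h)$, so
$E_n=O(h/d)$. As $F(0)$ is real, $\Im F(E_n)=O(h/d)$. On the other hand
$F(E_n)=t_n^--t_n^+$, so \eqref{eq:depth} gives $\Im F(E_n)=O(d+h|\log h|)$. One of
these two bounds is $O(\sqrt h)$.

For (c), note that by (a) the point $x_j$ can only be on the boundary of a wedge.
By symmetry, assume that it is the left one. If $\Re t_j^-<-2h$, then $x_{j+1}$ would
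be inside the wedge. If $\Re t_j^->2h$, then $x_{j-1}$ would be. So
$|t_j^-/h+\ii K|\le3$.

Take any sequence of such orbits with $h\to0$, and pass to a subsequence with
$t_j^-/h\to\sigma$. By Lemma~\ref{lem:step}, $t^-_{j+m}/h\to\sigma+m$ for each
$m\in\ZZ$. By \eqref{eq:dist}, the increments of $E$ are dominated by
$C/(1+m^2)$. Summing \eqref{eq:jump}, and using $\Im\sigma<0$,
\[
E_n\to A\sum_{m\in\ZZ}\Big(\frac1{\sigma+m-\ii\varsigma}
-\log\Big(1+\frac1{\sigma+m}\Big)\Big)
=\pi A\,\big(\cot\pi(\sigma-\ii\varsigma)-\ii\big).
\]
The cotangent omits the value $\ii$. So the limit is bounded away from zero on the
disc $|\sigma+\ii K|\le3$.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:noncoinc}}

Take $K$ so large that $F(E)\neq F(0)$ for $0<|E|\le C/K$. This is possible by
Lemma~\ref{lem:sep}. Suppose that the separatrices coincide for arbitrarily small
$h$.

The set of $s\in\mathcal R$ with $x_0,\dots,x_{2n}\in\DD$ is relatively open. By
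\eqref{eq:euler} it contains the part $\Im s\le\rho/2$, where all $E_j$ are $O(h)$.
Let $\mathcal G$ be its connected component containing this part. The holomorphic
function $E_{2n}-E^s(\tau_{2n})$ vanishes for real $s$, hence on
$\overline{\mathcal G}$. So all of Lemma~\ref{lem:passage} applies on
$\overline{\mathcal G}$.

Put $\Psi(s)=F(E_n(s))-F(0)$. By (b),
\[
\Re\Psi^2=|\Psi|^2-2(\Im\Psi)^2\ge|\Psi|^2-Ch\qquad\text{on }\overline{\mathcal G}.
\]
At the points of $\overline{\mathcal G}\setminus\mathcal G$ the orbit touches $\pa\DD$.
There $c_K\le|E_n|\le C/K$ by (a) and (c), so $|\Psi|\ge c$ with $c>0$ independent of
$h$. The other boundary points of $\mathcal G$ lie on the bottom or on the vertical
sides of $\mathcal R$. Let $k=\pi/\tau_c$. The maximum principle for harmonic
functions gives
\[
\Re\Psi(s)^2\ge c^2\,\frac{\sinh(k\Im s)}{\sinh(k(\rho+\epsilon_1))}\,
\cos(k\Re s)-Ch\qquad\text{on }\mathcal G .
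\]
At $s=\ii\rho/2$ the right side tends to a positive constant as $h\to0$, whereas
$\Psi=O(h)$. This is a contradiction. \qed

\section{Transverse homoclinic orbits: Theorems \ref{thm:main} and
\ref{thm:split}}\label{sec:trans}

The difference $v^u(\phi)-v^u(2\pi-\phi)$ is analytic and odd about $\phi=\pi$. By
Proposition~\ref{prop:noncoinc} it is not identically zero. So along the symmetric
homoclinic orbit $\gamma$ the invariant manifolds have a contact of finite odd
order $m$.

\begin{lemma}\label{lem:twoloops}
Every neighborhood of the closure of $\gamma$ contains a transverse homoclinic
orbit. If $T\notin2\pi\ZZ$ and $B(\gamma)\ne0$, it can be chosen with nonzero
amplitude.
\end{lemma}

\begin{proof}
If $m=1$ we take $\gamma$ itself. Let $m\ge3$ and use the coordinates
\eqref{eq:moser}, in which $\Lambda>1$. The orbit $\gamma$ contains points $(0,y^-)$
and $(x^+,0)$. Near $(x^+,0)$ the product $xy$ vanishes to order $m$ on the unstable
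manifold. As $m$ is odd, this curve has a real analytic parameter $X$ with
$xy=X^m$. Let $x(X)$ be its first coordinate. In the same way, the stable manifold
near $(0,y^-)$ has a parameter $X'$ with $xy=X'^m$. Let $y(X')$ be its second
coordinate.

The map $P_J^k$ sends the point $X$ to the point $X'$ exactly when $X'=X$ and
\[
X=\big(x(X)y(X)\big)^{1/m}\Lambda(X^m)^{-k/m}.
\]
For large $k$ the right side is a contraction on $|X|\le C\Lambda(0)^{-k/m}$. It has
a fixed point $X\ne0$, which is a simple root of the equation. Since $X\neq0$, the
equation $X'^m=X^m$ is nondegenerate as well. So we obtain a transverse homoclinic
orbit $\gamma_k$ that follows $\gamma$ twice.

The sum of the distances between $\gamma_k$ and the corresponding points of the two
copies of $\gamma$ tends to zero as $k\to\infty$. By \eqref{eq:B}, there is a real
constant $\theta$ such that
\[
|B(\gamma_k)|=|B(\gamma)|\,\big|1+\ex^{\ii(kT+\theta)}\big|+o(1).
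\]
If $\ex^{\ii T}\ne1$ and $B(\gamma)\neq0$, this is nonzero for infinitely many $k$.
\end{proof}

Along $\gamma$ the variable $v$ is bounded, so $|L-L_0|\le C\sqrt\mu$. This proves
Theorem~\ref{thm:split}.

Now let $[e_-,e_+]$ avoid $\mathcal Z$. Lemmas~\ref{lem:amp} and \ref{lem:twoloops}
give (H1) and (H2) on $[\sJ(e_-),\sJ(e_+)]$ for all small $\mu$, with orbits in
$|L-L_0|\le C\sqrt\mu$. By \eqref{eq:H}, $G=-\tJ-1/(2L_0^2)+O(\sqrt\mu)$ in this
region, and so $\mathbf e=\sJ^{-1}(\tJ)+O(\sqrt\mu)$. Thus Theorem~\ref{thm:main}
follows from Theorem~\ref{thm:criterion}.

\section{Dynamics near the homoclinic channels: Theorem
\ref{thm:criterion}}\label{sec:mart}

Here $\mu$ is fixed. Replace $J$ by $J-\Re(\eps U(J))$, which changes it by $O(e_0)$.
The map keeps the form \eqref{eq:return}, with $\sa=\sa^0$ at $\eps=0$.

Conditions (H1) and (H2) are open, so they hold near a compact interval $\JJ'$
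whose interior contains $\JJ$. Cover $\JJ'$ by the interiors of finitely many
compact intervals $\JJ_i$. We choose them so that on each $\JJ_i$ there is an
analytic family of transverse homoclinic orbits $\gamma_i$ with amplitudes
$|B_i|\ge c>0$. Let $(w_i)$ be a smooth partition of unity near $\JJ'$, subordinate
to this cover. A \emph{letter} is a pair $\al=(i,k)$ with $k\in\{0,1\}$. Its weight is
$w_\al=w_i/2$.

When we complexify, we treat $\eps$, $\sa$ and similar quantities as vectors of
$\RR^2$, on which $\ex^{\ii\st}$ acts as a rotation matrix.

\subsection{The separatrix map}

In the coordinates \eqref{eq:moser}, $\gamma_i$ contains points $(0,y_i^-)$ and
$(x_i^+,0)=P_J^{m_i}(0,y_i^-)$. A \emph{block} of type $\al$ is an orbit segment made
of $N$ iterates near the saddle, $m_i$ iterates along $\gamma_i$, and $N+k$ further
iterates near the saddle. We take $\de$ small, then $N$ large, then $e_0$ small. In
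$O(\de)$ the constants do not depend on $\de$ or $N$. The next lemma writes the
blocks in Shilnikov's cross form.

\begin{lemma}\label{lem:block}
For $J\in\JJ_i$, $\eps$ small and $|x|,|\hat y|\le2\de$, there is a block of type
$\al$ from $(J,\eps,x,y)$ to
$(J+\Re(\eps\sa_\al),\ex^{\ii\st_\al}\eps,\hat x,\hat y)$. The quantities $y$,
$\hat x$, $\st_\al$ and $\sa_\al$ are holomorphic functions of $(J,\eps,x,\hat y)$, for
$(J,\eps)$ near $\JJ_i\times\{0\}$, and
\[
|y|,|\hat x|\le\de^2,\qquad \st_\al=\theta_i(J)+kT_J+O(\de),\qquad
\sa_\al=a_i(J)+O(\de).
\]
For real $J$, the time $\theta_i$ is real and $|a_i|=|B_i|$.
\end{lemma}

\begin{proof}
Let $\eps=0$ and $\Lambda_0=|\Lambda(J,0)|$. Write $P_J^{m_i}=(G_1,G_2)$ near
$(0,y_i^-)$. Transversality means that $\pa_yG_2\neq0$. The $N$-th point $(x',y')$ of
the block must solve
\[
x'=x\,\Lambda(x'y')^{-N},\qquad
G_2(x',y')=\hat y\,\Lambda\big((G_1G_2)(x',y')\big)^{-N-k}.
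\]
Near $(0,y_i^-)$ the right sides are exponentially small in $N$, together with their
derivatives. So there is a unique nondegenerate solution, and it lies within
$O(\de\Lambda_0^{-N})$ of $(0,y_i^-)$. Hence $y,\hat x=O(\Lambda_0^{-N})$.

A point at $j$ steps from the nearer end of the block lies within
$O(\de\Lambda_0^{-j})$ of the corresponding point of $\gamma_i$. These distances add
up to $O(\de)$. Let $\theta_i$ be the duration of the corresponding segment of
$\gamma_i$ for $k=0$. The formula for $\st_\al$ follows. The coefficient $\sa_\al$ is
the sum of $\sa^0\ex^{\ii t_j}$ along the block. By \eqref{eq:B}, it equals $B_i$ times
a phase independent of $k$, up to $O(\de)$.

Finally, with $N$ fixed, the implicit function theorem extends the solution to
small $\eps$ and to complex $J$.
\end{proof}

\subsection{A Markov chain of unstable curves}

Let $\mathcal X$ be the Banach space of triples $\xi=(\chi,\vartheta,\upsilon)$ of
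bounded holomorphic functions on the unit disc, with $\vartheta(0)=0$ and
$\upsilon(0)=0$. Here $\chi$ and $\vartheta$ are scalar, and $\upsilon$ has two
components, like $\sa$. Let $\mathcal B$ be its open unit ball. A \emph{state}
$(J,\eps,\xi)$, with $\xi\in\mathcal B$ real on the real axis, represents the curve
\[
\eta\mapsto\big(J+\Re(\eps\upsilon(\eta)),\ \ex^{\ii\vartheta(\eta)}\eps,\
\de\chi(\eta),\ \de\eta\big),\qquad -1<\eta<1 .
\]

We look for the blocks of type $\al$ that start on this curve and end at
$\hat y=\de\hat\eta$. By Lemma~\ref{lem:block}, the starting parameter $\eta$ is a
fixed point of a holomorphic map of the unit disc into $\{|\eta|\le\de\}$. So it is
unique, and it is holomorphic in $\hat\eta$ and in the state. Define
\[
\Phi(\hat\eta)=\vartheta(\eta)+\st_\al,\qquad
A(\hat\eta)=\upsilon(\eta)+\ex^{\ii\vartheta(\eta)}\sa_\al,
\]
and put $\Phi_\al=\Phi(0)$, $A_\al=A(0)$. The endpoints of these blocks form the curve
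of the state
\begin{equation}\label{eq:chain}
\hat J=J+\Re(\eps A_\al),\qquad \hat\eps=\ex^{\ii\Phi_\al}\eps,\qquad
\hat\xi=\Xi_\al:=\big(\hat x/\de,\ \Phi-\Phi_\al,\ \ex^{-\ii\Phi_\al}(A-A_\al)\big).
\end{equation}
By the Schwarz lemma, $\vartheta(\eta)$ and $\upsilon(\eta)$ are $O(\de)$. So the
functions in \eqref{eq:chain} are holomorphic in $(J,\eps,\xi)$, and on all of
$\mathcal B$,
\begin{equation}\label{eq:small}
\Xi_\al=O(\de),\qquad \Phi_\al=\theta_i+kT+O(\de),\qquad A_\al=a_i+O(\de).
\end{equation}

Start from the state $(J^*,e_0\ex^{\ii t_0},0)$. At each step choose the letter $\al$
with probability $w_\al(J)$ and apply \eqref{eq:chain}. Stop when $J$ leaves $\JJ'$.
This is a Markov chain $(J_n,\eps_n,\xi_n)$ with $|\eps_n|=e_0$. We denote its
transition operator by $\PP$.

The maps $\hat\eta\mapsto\eta$ are contractions. So an infinite sequence of letters
determines a unique point of the initial curve whose orbit follows these blocks. If
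the chain stops, we take the point that ends at $\eta=0$ on the last curve. Let
$\nu_{e_0}$ be the law of this point.

After $n$ blocks the orbit lies on the $n$-th curve. Its Jacobi constant is
$J_n+O(e_0)$ throughout the next block. The elapsed time is
\[
t_n+O(1),\qquad t_n=\sum_{j<n}\Phi_{\al_j},
\]
because the terms $\vartheta$ telescope. It therefore suffices to prove the limit
theorem for $J_n$ as a function of $e_0^2t_n$.

\subsection{The martingale analysis}

From now on $\Phi_\al$, $A_\al$ and $\Xi_\al$ are evaluated at $\eps=0$, except in the
definition of $t_n$. Let $\mathcal O$ be the Banach space of bounded holomorphic
functions on $\mathcal B$. For $m=0,1,2$ define operators on $\mathcal O$ by
\[
\PP_mV=\sum_\al w_\al(J)\,\ex^{\ii m\Phi_\al}\,V\circ\Xi_\al .
\]
They depend smoothly on $J$ in operator norm. If $V$ is a smooth function of $J$ with
values in $\mathcal O$, Taylor's formula gives
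\begin{equation}\label{eq:taylor}
\PP(\eps^mV)=\eps^m\PP_mV+O(e_0^{m+1}).
\end{equation}

By \eqref{eq:small} and the Schwarz lemma, $V\circ\Xi_\al=V(0)+O(\de)\|V\|$. Summing
first over $k\in\{0,1\}$ and using (H1),
\[
\|\PP_m\|\le|\cos(mT/2)|+O(\de)<1,\qquad m=1,2 .
\]
So $1-\PP_1$ and $1-\PP_2$ are invertible. The operator $\PP_0$ fixes the constants and
has norm $O(\de)$ modulo constants. Hence $\PP_0^nV$ converges to a constant
$\pi_J(V)$, and $V-\pi_J(V)=(1-\PP_0)V'$ for some $V'\in\mathcal O$. Both $\pi_J(V)$ and
$V'$ are smooth in $J$. The number $\pi_J(V)$ is a limit of averages of values of $V$ at
real points.

Together with \eqref{eq:taylor}, this has the following consequence. Let $G_0$ and
$G_2$ be smooth in $J$ with values in $\mathcal O$, with $G_0$ real at real points and
$\pi_J(G_0)=0$. Then there is a function $V_2=O(e_0^2)$ of the state such that
\begin{equation}\label{eq:cobound}
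|\eps|^2G_0+\Re(\eps^2G_2)=V_2-\PP V_2+O(e_0^3).
\end{equation}

\emph{Removing the first order.} Put
\[
V_1=(1-\PP_1)^{-1}\sum_\al w_\al A_\al,\qquad \tilde J=J+\Re(\eps V_1).
\]
The increment of $\tilde J$ under the letter $\al$ is $\Re(\eps D_\al)+O(e_0^2)$, where
\[
D_\al=A_\al+\ex^{\ii\Phi_\al}V_1\circ\Xi_\al-V_1,\qquad \sum_\al w_\al D_\al=0 .
\]
So the conditional mean of this increment is a real quadratic form in $\eps$, up to
$O(e_0^3)$. We write it as $|\eps|^2Q_0+\Re(\eps^2Q_2)$. The conditional mean of its
square is
\[
\tfrac12|\eps|^2\sum_\al w_\al|D_\al|^2
+\tfrac12\Re\Big(\eps^2\sum_\al w_\al D_\al^2\Big)+O(e_0^3).
\]
Define the smooth functions
\begin{equation}\label{eq:coeff}
\bar t=\pi_J\Big(\sum_\al w_\al\Phi_\al\Big)>0,\qquad
\bb=\frac{\pi_J(Q_0)}{\bar t},\qquad
\bs^2=\frac1{2\bar t}\,\pi_J\Big(\sum_\al w_\al|D_\al|^2\Big).
\end{equation}

\emph{The variance is positive.} The norm of $V_1$ is bounded independently of $\de$
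and $N$. Its defining equation and \eqref{eq:small} then give $V_1=V_1(0)+O(\de)$. Hence
\[
D_{(i,k)}=a_i+\big(\ex^{\ii(\theta_i+kT)}-1\big)V_1(0)+O(\de).
\]
Subtracting the cases $k=0$ and $k=1$ bounds $|V_1(0)|$, because $\ex^{\ii T}\neq1$. It
follows that
\[
|B_i|=|a_i|\le C\big(|D_{(i,0)}|+|D_{(i,1)}|+\de\big).
\]
For small $\de$, the sum $\sum w_\al|D_\al|^2$ is therefore bounded below at all real
points. Thus $\bs>0$.

\emph{Passing to the limit.} Let $\mathcal L=\bb\,\pa_J+\frac12\bs^2\pa_J^2$, and let
$\varphi$ be a smooth function. Consider
\[
\mathcal N_n=\varphi(\tilde J_n)
-e_0^2\sum_{j<n}(t_{j+1}-t_j)\,\mathcal L\varphi(J_j).
\]
By Taylor's formula, the conditional mean of its increment is
$|\eps|^2G_0+\Re(\eps^2G_2)+O(e_0^3)$, where
\[
G_0=Q_0\,\varphi'+\tfrac14\varphi''\sum_\al w_\al|D_\al|^2
-\mathcal L\varphi\sum_\al w_\al\Phi_\al .
\]
By \eqref{eq:coeff}, $\pi_J(G_0)=0$. So \eqref{eq:cobound} shows that, until the chain
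stops, $\mathcal N_n$ is a martingale up to an error $O(e_0^2+ne_0^3)$. For
$n=O(e_0^{-2})$ this error is $O(e_0)$.

Let $n(s)$ be the first $n$ with $e_0^2t_n\ge s$. It is a stopping time. The increments
of $t_n$ lie between two positive constants, so $n(s)=O(1+se_0^{-2})$. The process
$\tilde J_n$ is a martingale with increments $O(e_0)$ plus a drift of $O(e_0^2)$ per
step. By Burkholder's inequality and Kolmogorov's criterion, the processes
$\tilde J_{n(s)}$ are tight, with continuous limits.

By optional stopping applied to $\mathcal N_n$, every limit solves the martingale
problem for $\mathcal L$ until it reaches $\pa\JJ'$. A martingale problem with smooth
coefficients has a unique solution up to the exit time from an interval, namely the
law of the corresponding It\^o equation \cite[Chs.~4 and 5]{EK}. Since $\bs>0$, this
diffusion leaves $\JJ$ immediately after reaching $\pa\JJ$. So stopping on $\pa\JJ$ is
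almost surely a continuous operation on its paths, and the stopped processes converge.

Finally, for small $\de$ and $e_0$ the blocks are as close as we wish to the orbits
$\gamma_i$. This completes the proof of Theorem~\ref{thm:criterion}, and with it the
proof of Theorem~\ref{thm:main}. \qed

\end{document}
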